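\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\FP}{\mathrm{FP}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\inte}{int}

\title[Virtually Fibering over Every Field]{Virtually Fibering Arithmetic Hyperbolic Manifolds over Every Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

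\begin{abstract}
We show that a closed arithmetic hyperbolic $n$-manifold $M$ of simplest type satisfies the Singer conjecture in every characteristic: its $L^2$-Betti numbers over any field vanish outside degree $n/2$. For odd $n$ it follows that a finite index subgroup of $\pi_1(M)$ maps onto $\ZZ$ with a kernel that is a Poincar\'e duality group of dimension $n-1$ over every field. For even $n$ we obtain a kernel of type $\FP_{n/2-1}$ over every field, and this degree is optimal. The proof uses no analysis. It studies the limit sets of infinite cycles in the sphere at infinity.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{algebraic fibration} of a group is an epimorphism onto $\ZZ$ whose kernel is finitely generated. The model is a manifold that fibers over the circle. For closed hyperbolic $3$-manifolds the algebraic and the topological notions agree (Stallings~\cite{Sta}), and some finite cover always fibers (Agol~\cite{Agol13}). The main question of the subject is whether hyperbolic manifolds virtually fiber in every odd dimension. Cusped examples have been found in dimensions $5$ and $7$ \cite{IMM,Guo}, but no closed example is known above dimension $3$.

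Jankiewicz, Norin and Wise~\cite{JNW} devised a combinatorial game that produces virtual algebraic fibrations of right-angled Coxeter groups. Fiz Pontiveros, Glebov and Karpas~\cite{FGK} showed that in the random graph process the game can be won as soon as the minimum degree reaches $2$. The game also yields fibrations of hyperbolic groups of large dimension~\cite{IMN}. These are not manifold groups, however, and compact right-angled hyperbolic polytopes do not exist above dimension $4$.

In high dimensions the standard closed hyperbolic manifolds are arithmetic. Let $k\subset\RR$ be a totally real number field with ring of integers $\mathcal O_k$. Let $q$ be a quadratic form over $k$ which has signature $(n,1)$ and is definite at all other real places. A manifold $M=\Gamma\backslash\HH^n$ is \emph{arithmetic of simplest type} if $\Gamma$ is commensurable with the image of some such $O(q,\mathcal O_k)$ in $\Isom(\HH^n)$. Closed examples exist for every $n\geq2$, and for even $n$ all arithmetic hyperbolic manifolds are of this type. Their groups virtually embed in right-angled Artin and Coxeter groups \cite{HW,BHW}, and so they virtually satisfy Agol's RFRS condition~\cite{Agol08}.

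If $\Gamma$ is a finitely generated RFRS group and $\FF$ is a field, then $\FF\Gamma$ embeds in a canonical division ring $\cD_{\FF\Gamma}$~\cite{Jai}. The \emph{$L^2$-Betti numbers over $\FF$} are
\[b_i^{(2)}(\Gamma;\FF)=\dim_{\cD_{\FF\Gamma}}H_i(\Gamma;\cD_{\FF\Gamma}).\]
They are multiplicative under passing to finite index, so $b_i^{(2)}(M;\FF)$ is defined for the closed manifolds above. For $\FF=\QQ$ they are the classical $L^2$-Betti numbers. These numbers decide which homological finiteness properties over fields a virtual fiber can have.

\begin{theorem}[Kielak~\cite{Kie}, Fisher~\cite{Fis}, Fisher--Italiano--Kielak~\cite{FIK}]\label{KF}
Let $\Gamma$ be a RFRS group which is the fundamental group of a closed orientable aspherical $n$-manifold, where $n\geq1$.
\begin{enumerate}[(a)]
\item Some finite index subgroup of $\Gamma$ maps onto $\ZZ$ with kernel of type $\FP_r(\FF)$ if and only if $b_i^{(2)}(\Gamma;\FF)=0$ for all $i\leq r$.
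\item If this holds for every field, then one epimorphism serves for all fields. If moreover $r=n$, its kernel can be taken to be an orientable Poincar\'e duality group of dimension $n-1$ over every field.
\end{enumerate}
\end{theorem}

The Singer conjecture asks for the $L^2$-Betti numbers of a closed aspherical $n$-manifold to vanish outside degree $n/2$. Dodziuk~\cite{Dod} proved it for hyperbolic manifolds and $\FF=\QQ$ by means of harmonic forms. This gives virtual fibrations over $\QQ$, as observed by Llosa Isenrich, Martelli and Py~\cite{LMP}. The vanishing passes to $\FF_p$ for all primes outside a finite set depending on $M$~\cite{AOS24}. The remaining primes were left open, as Fisher points out in~\cite{Fis}, and a failure at any one of them would prevent every finite cover of $M$ from fibering. Such failures occur for closely related manifolds. For each odd prime $p$, Avramidi, Okun and Schreve \cite{AOS21,AOS24} constructed closed aspherical manifolds of odd dimension with a non-zero $L^2$-Betti number over $\FF_p$, and their fundamental groups can be taken hyperbolic and special.

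Our main result is that there are no exceptional primes, in any dimension.

\begin{theorem}\label{Main}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type, where $n\geq2$. Then
\[b_i^{(2)}(M;\FF)=0\qquad\text{for every field $\FF$ and every $i\neq n/2$.}\]
In particular, some finite index subgroup of $\pi_1(M)$ maps onto $\ZZ$ with a kernel $N$ as follows.
\begin{enumerate}[(a)]
\item If $n$ is odd, then $N$ is an orientable Poincar\'e duality group of dimension $n-1$ over every field.
\item If $n$ is even, then $N$ is of type $\FP_{n/2-1}$ over every field, and of type $\FP_{n/2}$ over none.
\end{enumerate}
\end{theorem}

This has the following consequences for the ordinary homology of finite covers.

\begin{corollary}\label{growth}
Let $M$ be as in Theorem~\ref{Main}.
\begin{enumerate}[(a)]
\item For every field $\FF$ and $\varepsilon>0$ there is a finite cover $M'$ of $M$ such that every finite cover $M''$ of $M'$ satisfies, for all $i$,
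\[\left|\frac{b_i(M'';\FF)}{\deg(M''\to M)}-b_i^{(2)}(M;\QQ)\right|<\varepsilon.\]
\item If $n$ is odd, then $M$ has finite covers $M_d$ of unbounded degree for which the group $H_*(M_d;\ZZ)$ has a bounded number of generators.
\end{enumerate}
\end{corollary}

We do not prove that $N$ is finitely presented or of type $\FP$ over $\ZZ$. So Theorem~\ref{Main} settles virtual fibering of these manifolds at the level of homology with field coefficients, but it does not produce a fiber bundle.

The idea of the proof is the following. If $b_j^{(2)}(M;\FF)\neq0$, we find an infinite $j$-cycle $z$ in $\HH^n$ whose limit set carries homology of degree $j-1$. Every geodesic ray towards this limit set is unbounded in a certain nilpotent cover. We then perturb $z$ to a cycle $y$ whose limiting rays are all bounded in a prescribed virtually polycyclic cover. In this way the limit set of $y$ can be made to avoid any finite number of translates of the limit set of $z$ under the commensurator of $\Gamma$. If $j>n/2$, both limit sets have at least half the dimension of the sphere, and we show that some translates must cross, however wild the sets are. Playing a cycle against a rotated copy of itself is suggested by self-duality arguments in percolation, such as those in~\cite{DKS}.

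In Section~\ref{sec:grid} we set up the class of infinite cycles that we use, and in Section~\ref{sec:limit} we study their limit sets. Section~\ref{sec:cross} proves the crossing statement and can be read on its own. The perturbation is constructed in Section~\ref{sec:construction}, and Section~\ref{sec:proof} completes the proof.

\subsection{Notation}
The field $\FF$ is fixed, and homology has coefficients in $\FF$ unless others are shown. We write $S$ for the sphere at infinity of $\HH^n$ and fix a point $o\in\HH^n$. The \emph{limit set} $\Lambda(Y)$ of $Y\subseteq\HH^n$ is the set of its accumulation points in $S$. For a set $E$ of isometries we put $\Lambda(E)=\Lambda(Eo)$. The monoid generated by a subset $A$ of a group is denoted by $A^*$.

\section{Grid Cycles}\label{sec:grid}

In Sections~\ref{sec:grid}, \ref{sec:limit} and~\ref{sec:construction}, $\Gamma$ is a cocompact lattice in $\Isom(\HH^n)$ which is residually torsion-free nilpotent.

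Let $\Gamma_i$ consist of the elements that have a positive power in the $i$th term of the lower central series. Then $\Gamma=\Gamma_1\geq\Gamma_2\geq\cdots$ is a central series with trivial intersection, and its factors are finitely generated free abelian groups. Choose homomorphisms $\lambda_i\colon\Gamma_i\to\RR$ with kernel $\Gamma_{i+1}$, and call $g\in\Gamma_i\setminus\Gamma_{i+1}$ \emph{positive} if $\lambda_i(g)>0$. This defines a total order on $\Gamma$ which is invariant under multiplication on both sides.

Let $\FF((\Gamma))$ be the set of formal sums $x=\sum_g x(g)g$ with well-ordered support. By the theorem of Malcev and Neumann~\cite{Neu}, each coefficient of a product of two such sums receives only finitely many contributions, and $\FF((\Gamma))$ is a division ring. Moreover, $A^*$ is well-ordered whenever $A$ is a well-ordered set of positive elements, and $(1-x)^{-1}=\sum_{i\geq0}x^i$ whenever $x$ has positive support.

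Arbitrary well-ordered sets are too large for our purposes. We use a non-commutative version of the grid-based series of~\cite{vdH}.

\begin{definition}
Let $K\leq\Gamma$. A \emph{$K$-grid} is a subset of a set $hA^*$, where $h\in K$ and $A\subset K$ is a finite set of positive elements. Let $D_K\subseteq\FF((\Gamma))$ consist of the series whose support is a $K$-grid. When $K=\Gamma$ we simply say \emph{grid} and write $D$.
\end{definition}

Since the order is invariant under conjugation, $gD_Kg^{-1}=D_{gKg^{-1}}$ for all $g\in\Gamma$.

\begin{lemma}\label{division}
$D_K$ is a division ring containing $\FF K$.
\end{lemma}

\begin{proof}
We have $hA^*\cdot h'B^*\subseteq hh'(h'^{-1}Ah'\cup B)^*$. If $h<h'$, then $hA^*\cup h'B^*\subseteq h(A\cup B\cup\{h^{-1}h'\})^*$, and if $h=h'$ the union lies in $h(A\cup B)^*$. So $K$-grids are closed under products and finite unions, and $D_K$ is a ring containing $\FF K$.

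A non-zero element of $D_K$ has the form $\alpha g(1-x)$, where $\alpha\in\FF^\times$, $g\in K$, and $x\in D_K$ has positive support. It therefore suffices to show that the positive elements of $hA^*$ lie in $B^*$ for some finite set $B\subset K$ of positive elements.

Consider the words $w$ in the alphabet $A$ with $hw>1$. By Higman's lemma~\cite{Hig}, there are finitely many of them, say $w_1,\ldots,w_r$, such that each of these words contains some $w_i$ as a subsequence. If $w_i=a_1\cdots a_s$ and $w=v_0a_1v_1\cdots a_sv_s$, then
\[hw=hw_i\prod_{l=0}^{s}(a_{l+1}\cdots a_s)^{-1}v_l(a_{l+1}\cdots a_s).\]
So we can let $B$ consist of the elements $hw_i$ and the conjugates of the letters of $A$ by the suffixes of the $w_i$.
\end{proof}

Lift a finite triangulation of $\Gamma\backslash\HH^n$, with oriented simplices, to $\HH^n$. From now on simplicial chains and cochains on $\HH^n$ may have infinite support. The \emph{support} of a chain or cochain $y$ is the union of the closed simplices on which it is non-zero, and $\Lambda(y)$ is the limit set of the support. For a cochain $u$ and a chain $y$ we write $\langle u,y\rangle=\sum_\sigma u(\sigma)y(\sigma)$ whenever this sum is finite.

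\begin{definition}
A \emph{$K$-grid chain} is a chain of the form
\[y=\sum_{i=1}^r x_i\sigma_i=\sum_{i=1}^r\sum_{g\in K}x_i(g)\,g\sigma_i,\]
where $x_i\in D_K$ and the $\sigma_i$ are simplices. It is a \emph{$K$-grid cycle} if $\partial y=0$.
\end{definition}

We can always take the $\sigma_i$ in distinct $K$-orbits. Then $x_i(g)$ is the coefficient of $g\sigma_i$ in $y$, so $\Lambda(y)$ is the limit set of the $K$-grid $\bigcup_i\supp x_i$. If $C_*$ is the complex of finite chains, then the grid chains form the complex $D\otimes_{\FF\Gamma}C_*$, whose homology is $H_*(\Gamma;D)$.

\begin{example}
Let $\Gamma=\langle t\rangle$ act on the line, with $t>1$. Then $D=\FF((t))$. Each vertex bounds a ray in the positive direction, and this ray is a grid chain. The whole line is not a grid chain. Hence $H_*(\Gamma;D)=0$.
\end{example}

\begin{example}
Let $n=2$, let $o$ be a vertex, and let $a,b\in\Gamma$ be positive elements that do not commute. If $e_a$ and $e_b$ are edge paths from $o$ to $ao$ and $bo$, then $(1-a)^{-1}e_a-(1-b)^{-1}e_b$ is a grid cycle. Its limit set is the $0$-sphere formed by the attracting fixed points of $a$ and $b$.
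\end{example}

A non-zero homology class is detected by a cocycle that runs off in the negative direction.

\begin{proposition}\label{pair}
If $H_j(\Gamma;D)\neq0$, then there are a grid $j$-cycle $z$, an $\FF$-valued $j$-cocycle $u$ on $\HH^n$ and a grid $E$ such that $\langle u,z\rangle=1$ and $\Lambda(u)\subseteq\Lambda(E^{-1})$.
\end{proposition}

\begin{proof}
Let $z$ represent a non-zero class. As $D$ is a division ring, there is a $D$-linear map $f\colon D\otimes_{\FF\Gamma}C_j\to D$ which vanishes on boundaries and has $f(z)=1$. Let $u(\sigma)$ be the coefficient of the identity in $f(\sigma)$. Then $u$ is a cocycle.

Let $\sigma_1,\ldots,\sigma_r$ represent the $\Gamma$-orbits of $j$-simplices. The value $u(g\sigma_i)$ is the coefficient of $g^{-1}$ in $f(\sigma_i)$, so we can take $E=\bigcup_i\supp f(\sigma_i)$. If $z=\sum x_i\sigma_i$, then $\langle u,z\rangle$ is the coefficient of the identity in $\sum x_if(\sigma_i)=1$.
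\end{proof}

\section{Limit sets of grids}\label{sec:limit}

In this section we show that a word in positive letters follows a geodesic, and draw three consequences. Fix a finite generating set of $\Gamma$. Let $\|g\|$ be the word length of $g$, and let $\|g\|_i\leq\|g\|$ be the word length of its image in $\Gamma/\Gamma_i$.

\begin{lemma}\label{poly}
Let $A$ be a finite set of positive elements, and let $c$ be such that $A\cap\Gamma_c=\emptyset$. There is a polynomial $f$ with non-negative coefficients such that $\ell\leq f(\|w\|_c)$ whenever $w$ is a product of $\ell$ letters from $A$.
\end{lemma}

\begin{proof}
Let $\ell_i$ be the number of letters of $w$ outside $\Gamma_i$, so that $\ell_1=0$ and $\ell_c=\ell$. It is enough to bound $\ell_{i+1}$ by a polynomial in $\ell_i$ and $\|w\|_c$, for each $i<c$.

The image of $\Gamma_i$ is central in $\Gamma/\Gamma_{i+1}$. So $w\equiv w'w''$ modulo $\Gamma_{i+1}$, where $w'$ is formed by the $\ell_i$ letters outside $\Gamma_i$ and $w''$ by the $\ell_{i+1}-\ell_i$ letters in $\Gamma_i\setminus\Gamma_{i+1}$. Hence
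\[\|w''\|_{i+1}\leq\|w\|_c+C\ell_i\qquad\text{and}\qquad\lambda_i(w'')\geq\kappa(\ell_{i+1}-\ell_i),\]
where $C,\kappa>0$ depend only on $A$. Subgroups of finitely generated nilpotent groups are at most polynomially distorted~\cite{Osi}. Applied to $\Gamma_i/\Gamma_{i+1}\leq\Gamma/\Gamma_{i+1}$, this bounds $\lambda_i(w'')$ by a polynomial in $\|w''\|_{i+1}$, as required.
\end{proof}

The next proof adapts the usual proof of the Morse lemma \cite[III.H.1.7]{BH}.

\begin{lemma}\label{morse}
Let $A$ be a finite set of positive elements. There is a constant $C$ such that, for all $h\in\Gamma$ and $\xi\in\Lambda(hA^*)$, the ray from $ho$ to $\xi$ lies within distance $C$ of $hA^*o$.
\end{lemma}

\begin{proof}
We may assume that $h=1$. Let $w=a_1\cdots a_\ell$ with $a_i\in A$, and let $\gamma$ be the piecewise geodesic path through the points $a_1\cdots a_io$, for $0\leq i\leq\ell$. The orbit map of $\Gamma$ is a quasi-isometry. So Lemma~\ref{poly}, applied to the subwords of $w$, gives an increasing polynomial $f_1$ depending only on $A$ such that a subpath of $\gamma$ with endpoints at distance $s$ has length at most $f_1(s)$.

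Let $p$ be a point of the segment $[o,wo]$ at maximal distance $R$ from $\gamma$, and suppose that $R>0$. On each side of $p$, take the point of the segment at distance $2R$ from $p$, or the endpoint if that is closer. Join each of these two points to a nearest point of $\gamma$, and connect the two nearest points along $\gamma$. The resulting path has length at most $2R+f_1(6R)$ and avoids the open ball of radius $R$ about $p$. Its endpoints lie in opposite directions from $p$, so its length is at least $\pi\sinh R$. Thus $R$ is bounded in terms of $A$.

Hence all segments $[o,wo]$ with $w\in A^*$ lie in a fixed closed neighbourhood of $A^*o$. The ray to $\xi$ is a limit of such segments.
\end{proof}

For $K\leq\Gamma$, call $\xi\in S$ \emph{$K$-bounded} if some ray to $\xi$, and hence every such ray, stays within bounded distance of $Ko$.

\begin{proposition}\label{limits}
Let $E$ be a grid.
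\begin{enumerate}[(a)]
\item If $E$ is a $K$-grid, then every point of $\Lambda(E)$ is $K$-bounded.
\item For some $c$, no point of $\Lambda(E)$ is $\Gamma_c$-bounded.
\item If $F$ is a grid, then $\Lambda(E)\cap\Lambda(F^{-1})=\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is immediate from Lemma~\ref{morse}. For the other parts let $E\subseteq hA^*$.

(b) Choose $c$ with $A\cap\Gamma_c=\emptyset$, and suppose that $\xi\in\Lambda(E)$ is $\Gamma_c$-bounded. By Lemma~\ref{morse}, there are infinitely many elements $w\in A^*$ for which $hwo$ lies within a fixed distance of $\Gamma_co$. For these $\|w\|_c$ is bounded, which contradicts Lemma~\ref{poly}.

(c) Let $F\subseteq h'B^*$. Then $\Lambda(F^{-1})\subseteq\Lambda((B^{-1})^*)$. Lemma~\ref{morse} also applies to $B^{-1}$, as we see by changing the signs of all the $\lambda_i$. So a ray to a point of $\Lambda(E)\cap\Lambda(F^{-1})$ would stay within bounded distance of both $hA^*o$ and $(B^{-1})^*o$. There would then be an $s\in\Gamma$ and infinitely many $a\in A^*$ such that $ha=b^{-1}s$ for some $b\in B^*$. For these we have
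\[h^{-1}s=(h^{-1}bh)\,a.\]
Thus one element would be represented by arbitrarily long words in the positive letters $h^{-1}Bh\cup A$, again contradicting Lemma~\ref{poly}.
\end{proof}

\section{A crossing theorem}\label{sec:cross}

In this section $n\geq2$, $k$ is a subfield of $\RR$, and $q$ is a quadratic form of signature $(n,1)$ which is defined and anisotropic over $k$. After scaling $q$ and changing basis over $k$, we have
\[q(x,s)=q_0(x)-s^2\qquad(x\in\RR^n,\ s\in\RR),\]
with $q_0$ positive definite. We regard $\HH^n$ as the space of negative lines, and identify $S$ with $\{\xi\in\RR^n:q_0(\xi)=1\}$ by sending $\xi$ to the null line through $(\xi,1)$. Let $G_k$ be the image of $O(q,k)$ in $\Isom(\HH^n)$.

\begin{definition}
Let $P\subseteq S$ be a compact polyhedron, that is, a subcomplex of some triangulation of $S$. A compact set $Z\subseteq\inte P$ is \emph{$d$-essential in $P$} if $H_d(O)\to H_d(P)$ is non-zero for every neighbourhood $O\subseteq P$ of $Z$.
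\end{definition}

\begin{theorem}\label{crossing}
Let $2d\geq n-1$ and let $P\subseteq S$ be a compact polyhedron. There is a finite set $\Phi\subset G_k$ with the following property. Whenever $Z$ and $Z'$ are $d$-essential in $P$, we have $gZ\cap Z'\neq\emptyset$ for some $g\in\Phi$.
\end{theorem}

It is important that $\Phi$ does not depend on $Z$ and $Z'$. We will work with the join
\[Z*Z'=\{(t\xi,(1-t)\eta):\xi\in Z,\ \eta\in Z',\ 0\leq t\leq1\}\subset\RR^n\times\RR^n.\]
Put $Q(x,y)=q_0(x)-q_0(y)$. By a \emph{null plane} we mean an affine $n$-plane in $\RR^n\times\RR^n$ which is defined over $k$ and whose direction space is totally isotropic for $Q$. We first show that null planes give elements of $G_k$, and then that the join has to meet one of them.

\begin{lemma}\label{mobius}
For each null plane $\Pi$ there is $g_\Pi\in G_k$ such that $g_\Pi\xi=\eta$ whenever $\xi,\eta\in S$, $0\leq t\leq1$ and $(t\xi,(1-t)\eta)\in\Pi$.
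\end{lemma}

\begin{proof}
Define $\iota\colon\RR^n\times\RR^n\to\RR^{n+1}\times\RR^{n+1}$ by
\[\iota(x,y)=\Bigl(\bigl(x,\tfrac{1+Q(x,y)}2\bigr),\bigl(y,\tfrac{1-Q(x,y)}2\bigr)\Bigr).\]
If $\iota(x,y)=(v,v')$, then $q(v)-q(v')=Q-\frac14\bigl((1+Q)^2-(1-Q)^2\bigr)=0$, and the last coordinates of $v$ and $v'$ add up to $1$.

The function $Q$ is affine on $\Pi$, so $\iota|_\Pi$ is an injective affine map defined over $k$. Hence $\iota(\Pi)$ spans a subspace $U$ of dimension $n+1$ which is defined over $k$ and on which $q(v)=q(v')$. The intersection of $U$ with either factor is defined over $k$ and consists of isotropic vectors. It is zero because $q$ is anisotropic over $k$. So $U$ is the graph of an element $g\in O(q,k)$.

At the point $(t\xi,(1-t)\eta)$ we have $Q=2t-1$, and its image under $\iota$ is $\bigl(t(\xi,1),(1-t)(\eta,1)\bigr)$. If this lies in $U$, then $0<t<1$ and $g$ maps the line through $(\xi,1)$ to the line through $(\eta,1)$.
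\end{proof}

Let $W$ be the affine reflection group of $\RR^n$ generated by the signed permutations of the coordinates and the translations by $2\ZZ^n$. Put
\[\cA=\{(x,wx):x\in\RR^n,\ w\in W\}.\]
This is a locally finite union of affine $n$-planes, and it is invariant under translation by $2\ZZ^{2n}$. Its use here is inspired by the piecewise isometric folding maps of Brehm~\cite{Bre}. Combinatorially it is a Segre product, in the sense of~\cite{BW}, of two Coxeter complexes, and we adapt the standard shelling of a Coxeter complex~\cite{Bjo}.

\begin{lemma}\label{shell}
$\cA$ is $(n-1)$-connected.
\end{lemma}

\begin{proof}
We use the following standard facts~\cite{Hum}. The simplex $\Delta=\{0\leq x_1\leq\cdots\leq x_n\leq1\}$ meets each $W$-orbit exactly once. The reflections in its facets are Coxeter generators of $W$; let $\ell$ be the corresponding length. The stabiliser $W_p$ of $p\in\Delta$ is generated by the set $J(p)$ of generators that fix $p$. If $\ell(ws)>\ell(w)$ for all $s\in J(p)$, then $w$ is the unique shortest element of $wW_p$.

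The set $\cA$ is triangulated by the simplices $\Delta(v,w)=\{(vp,wp):p\in\Delta\}$, for $v,w\in W$. The point $(vp,wp)$ lies in $\Delta(v',w')$ exactly when $v'\in vW_p$ and $w'\in wW_p$. List these simplices in order of non-decreasing $\ell(v)+\ell(w)$.

Fix $(v,w)\neq(1,1)$, and let $I$ be the non-empty set of generators $s$ with $\ell(vs)<\ell(v)$ or $\ell(ws)<\ell(w)$. If $s\in I\cap J(p)$, then $(vp,wp)$ lies in both $\Delta(vs,w)$ and $\Delta(v,ws)$, and one of these is listed before $\Delta(v,w)$. If $I\cap J(p)=\emptyset$, then $v$ and $w$ are the unique shortest elements of their cosets, so every other listed simplex containing $(vp,wp)$ comes later.

Thus $\Delta(v,w)$ meets the union of the earlier simplices in the union of its facets indexed by $I$. That union is either contractible or the whole boundary. So adding $\Delta(v,w)$ either preserves the homotopy type or attaches an $n$-cell, and the lemma follows.
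\end{proof}

\begin{lemma}\label{approx}
For every $\delta>0$ there is a locally finite union $\cA_\delta$ of null planes with the following property. Every continuous map from a compact polyhedron of dimension at most $n$ to $\RR^{2n}$ is at uniform distance less than $\delta$ from a continuous map into $\cA_\delta$.
\end{lemma}

\begin{proof}
Tile $\RR^{2n}$ by the cubes with vertices in $2\ZZ^{2n}$. By Lemma~\ref{shell} we can construct, one orbit of cells at a time, a $2\ZZ^{2n}$-equivariant map from the $n$-skeleton of this tiling to $\cA$. By equivariance it moves points a bounded distance. A map from a polyhedron of dimension at most $n$ can be made piecewise linear by a small perturbation, and then pushed into the $n$-skeleton cube by cube. So there is a constant $C$ such that each of these maps is within $C$ of a map into $\cA$.

The planes of $\cA$ are defined over $\QQ$, and their direction spaces are totally isotropic for $\sum x_i^2-\sum y_i^2$. Over $k$, both this form and $Q$ are sums of $n$ hyperbolic planes, so there is an isometry $L\in GL_{2n}(k)$ from the former to $Q$. Take $\cA_\delta=\varepsilon L\cA$ for a sufficiently small rational number $\varepsilon>0$.
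\end{proof}

\begin{proof}[Proof of Theorem~\ref{crossing}]
We have $d\geq1$, and we may assume that $d\leq n-1$, since otherwise there are no essential sets. The join $P*P$ is homeomorphic to a compact polyhedron, so it is a retract of a compact polyhedral neighbourhood $T\subset\RR^{2n}$. Let $\delta$ be the distance from $P*P$ to $\RR^{2n}\setminus T$. Let $\Phi$ consist of the elements $g_\Pi$ for the finitely many planes $\Pi$ of $\cA_\delta$ that meet $P*P$.

By Lemma~\ref{mobius} it suffices to show that $\cA_\delta$ meets $Z*Z'$. Suppose that it does not. As $\cA_\delta$ is closed, it then misses $Y=O*O'$ for some compact polyhedral neighbourhoods $O,O'\subseteq P$ of $Z$ and $Z'$.

Since $\FF$ is a field, the K\"unneth formula for joins gives $H_{2d+1}(O*O')$ a natural direct summand $H_d(O)\otimes H_d(O')$. So $H_{2d+1}(Y)\to H_{2d+1}(P*P)$ is non-zero, and hence so is $H_{2d+1}(Y)\to H_{2d+1}(T)$. Put $e=2n-2d-2$, and note that $0\leq e\leq n-1$. By Alexander duality the map
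\[\widetilde H_e(\RR^{2n}\setminus T)\to\widetilde H_e(\RR^{2n}\setminus Y)\]
is non-zero. Therefore there is a singular $(e+1)$-chain $b$ in $\RR^{2n}$ such that $\partial b$ lies outside $T$ and does not bound in $\RR^{2n}\setminus Y$.

The chain $b$ is the image of a chain on a compact polyhedron of dimension $e+1\leq n$. By Lemma~\ref{approx} we can move it by less than $\delta$ to a chain $b'$ in $\cA_\delta$. The straight-line homotopy from $\partial b$ to $\partial b'$ avoids $P*P\supseteq Y$, and $b'$ also avoids $Y$. So $\partial b$ bounds in $\RR^{2n}\setminus Y$, a contradiction.
\end{proof}

\section{Construction}\label{sec:construction}

Suppose that $H_j(\Gamma;D)\neq0$ for some $j\geq2$, and take $z$ and $u$ from Proposition~\ref{pair}. By Proposition~\ref{limits}(c), the compact sets $\Lambda(z)$ and $\Lambda(u)$ are disjoint. Fix a compact polyhedron $P\subseteq S$ with
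\[\Lambda(z)\subseteq\inte P\qquad\text{and}\qquad P\cap\Lambda(u)=\emptyset.\]
If a $j$-chain $y$ has $\Lambda(y)\subseteq P$, then the sum $\langle u,y\rangle$ is finite.

\begin{definition}
A $j$-cycle $y$ is \emph{admissible} if $\Lambda(y)\subseteq\inte P$ and $\langle u,y\rangle=1$.
\end{definition}

The cycle $z$ is admissible. Keeping $u$ and $P$ fixed, we will construct admissible $K$-grid cycles for smaller and smaller subgroups $K$. We first check that Theorem~\ref{crossing} applies to their limit sets.

\begin{lemma}\label{essential}
If $y$ is admissible, then $\Lambda(y)$ is $(j-1)$-essential in $P$.
\end{lemma}

\begin{proof}
Use polar coordinates $\HH^n\setminus\{o\}=S\times(0,\infty)$. Let $X$ be the subcomplex of those simplices that have no $j$-face on which $u$ is non-zero. Let $O\subseteq P$ be a neighbourhood of $\Lambda(y)$. The simplices have bounded diameter and $P\cap\Lambda(u)=\emptyset$, so for large $r$ every simplex meeting $P\times[r,\infty)$ belongs to $X$. We also take $r$ so large that all points of $\supp y$ at distance at least $r$ from $o$ lie in $O\times[r,\infty)$.

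Let $y_r$ be the finite chain formed by the terms of $y$ whose simplices meet the closed ball of radius $r$ about $o$. The chain $y-y_r$ is supported in $O\times[r,\infty)$. Hence $\langle u,y_r\rangle=1$, and $\partial y_r=-\partial(y-y_r)$ is a finite cycle in $O\times[r,\infty)$.

If $H_{j-1}(O)\to H_{j-1}(P)$ were zero, then $\partial y_r$ would bound in $P\times[r,\infty)$, and so it would bound a finite simplicial chain $b$ in $X$. The cocycle $u$ would take the value $1$ on the finite cycle $y_r-b$. This is impossible because $\HH^n$ is contractible.
\end{proof}

One step of the construction has two parts. We expand a cycle as an infinite sum of cycles belonging to a smaller subgroup, and then we truncate the sum. In the next two lemmas, $K'$ is a normal subgroup of $K\leq\Gamma$, and $K/K'$ is finite or infinite cyclic.

\begin{lemma}\label{expand}
Let $y=\sum_{i=1}^rx_i\sigma_i$ be a $K$-grid cycle, with the $\sigma_i$ in distinct $K$-orbits. There are $K'$-grid cycles $\theta_1,\ldots,\theta_r$ such that $y=\sum_{i=1}^rx_i\theta_i$.
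\end{lemma}

\begin{proof}
Since $K$ normalises $D_{K'}$, the sum $R=\bigoplus_{g\in K/K'}D_{K'}g$ is a subring of $D_K$ containing $\FF K$. If $K/K'$ is finite, then $R$ is a domain of finite dimension over $D_{K'}$, so it is a division ring. If $K/K'$ is infinite cyclic, then $R$ is a skew Laurent polynomial ring over $D_{K'}$, so it has division with remainder. In both cases every matrix over $R$ can be put in row echelon form by invertible row operations over $R$.

Write $\partial\sigma_i=\sum_lB_{il}\tau_l$, where the $\tau_l$ lie in distinct $K$-orbits and $B$ is a finite matrix over $\FF K$. The row vector $x=(x_1,\ldots,x_r)$ satisfies $xB=0$. Choose $T\in GL_r(R)$ with $TB$ in row echelon form. Let $J$ be the diagonal matrix with entry $1$ at the zero rows of $TB$ and $0$ elsewhere, and put $\Theta=T^{-1}JT$. Then $\Theta B=0$.

The non-zero rows of $TB$ are linearly independent over $D_K$, because they are in echelon form. So $(xT^{-1})(TB)=0$ gives $xT^{-1}=xT^{-1}J$, that is, $x\Theta=x$. Now put $\theta_i=\sum_l\Theta_{il}\sigma_l$. These are $K'$-grid chains since $\Theta$ has entries in $R$, and they are cycles since $\Theta B=0$. Finally, $x\Theta=x$ says that $\sum x_i\theta_i=y$.
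\end{proof}

The coefficients $x_i$ in this expansion are the original ones. This is what keeps the truncation close to $y$ at infinity, although we have no control over the $\theta_i$.

\begin{lemma}\label{truncate}
If there is an admissible $K$-grid cycle, then there is an admissible $K'$-grid cycle.
\end{lemma}

\begin{proof}
Let $y$ be an admissible $K$-grid cycle, written as in Lemma~\ref{expand}, and put $E_i=\supp x_i$. Then $\Lambda(E_i)\subseteq\Lambda(y)$ and
\begin{equation}\label{sum}
y=\sum_{i=1}^r\sum_{g\in E_i}x_i(g)\,g\theta_i,
\end{equation}
where each simplex receives only finitely many contributions. Each $g\theta_i$ is a $K'$-grid cycle, because $g$ normalises $K'$. Choose a closed neighbourhood $V$ of $\Lambda(y)$ in $\HH^n\cup S$ which misses $\supp u$ and satisfies $V\cap S\subseteq\inte P$.

We claim that all but finitely many terms of \eqref{sum} are supported in $V$. Otherwise, for some $i$, there are distinct $g_1,g_2,\ldots\in E_i$ with $g_l\supp\theta_i\not\subseteq V$. After passing to a subsequence we have
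\[g_lo\to\xi\in\Lambda(y)\qquad\text{and}\qquad g_l^{-1}o\to\eta\in\Lambda(E_i^{-1}).\]
By the convergence property of isometries of $\HH^n$, the maps $g_l$ converge to the constant $\xi$ uniformly on compact subsets of $(\HH^n\cup S)\setminus\{\eta\}$. Proposition~\ref{limits}(c) shows that $\eta\notin\Lambda(\theta_i)$, so the closure of $\supp\theta_i$ is such a subset. Hence $g_l\supp\theta_i\subseteq V$ for large $l$, which proves the claim.

Let $y'$ be the sum of the finitely many terms of \eqref{sum} that are not supported in $V$. It is a $K'$-grid cycle, and $y-y'$ is supported in $V$. Therefore $\langle u,y'\rangle=\langle u,y\rangle=1$ and $\Lambda(y')\subseteq V\cap S\subseteq\inte P$.
\end{proof}

\begin{proposition}\label{steer}
Let $\Gamma'$ be a normal subgroup of finite index in $\Gamma$, and let $K$ be a normal subgroup of $\Gamma'$ with $\Gamma'/K$ polycyclic. Then there is an admissible $K$-grid cycle.
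\end{proposition}

\begin{proof}
There is a finite subnormal series from $\Gamma$ down to $K$ whose factors are finite or infinite cyclic. Start with $z$ and apply Lemma~\ref{truncate} along this series.
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

We first prove vanishing above the middle dimension for any lattice with two properties. We then check these properties for arithmetic manifolds and deduce the remaining statements.

\subsection{Vanishing above the middle dimension}

\begin{theorem}\label{vanish}
Let $k$, $q$ and $G_k$ be as in Section~\ref{sec:cross}, and let $\Gamma<\Isom(\HH^n)$ be a cocompact lattice satisfying the following:
\begin{enumerate}[(i)]
\item $\Gamma$ is residually torsion-free nilpotent,
\item $\Gamma\cap g^{-1}\Gamma g$ has finite index in $\Gamma$ for every $g\in G_k$.
\end{enumerate}
Then $H_j(\Gamma;D)=0$ for all $j>n/2$.
\end{theorem}

\begin{proof}
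Suppose that $H_j(\Gamma;D)\neq0$ for some $j>n/2$. Then $j\geq2$, and we take $z$, $u$ and $P$ as in Section~\ref{sec:construction}. Since $2(j-1)\geq n-1$, Theorem~\ref{crossing} applies to $P$ with $d=j-1$ and gives a finite set $\Phi\subset G_k$. By Proposition~\ref{limits}(b) there is a $c$ such that no point of $\Lambda(z)$ is $\Gamma_c$-bounded.

By (ii), $\Gamma$ has a normal subgroup $\Gamma'$ of finite index with $g\Gamma'g^{-1}\leq\Gamma$ for all $g\in\Phi$. Let $K$ be the kernel of the homomorphism
\[\Gamma'\to\prod_{g\in\Phi}\Gamma/\Gamma_c,\qquad h\mapsto(ghg^{-1}\Gamma_c)_{g\in\Phi}.\]
The group $\Gamma'/K$ is finitely generated and nilpotent, hence polycyclic. So Proposition~\ref{steer} gives an admissible $K$-grid cycle $y$.

By Lemma~\ref{essential}, both $\Lambda(y)$ and $\Lambda(z)$ are $(j-1)$-essential in $P$. By the choice of $\Phi$, there are $g\in\Phi$ and $\xi\in\Lambda(y)$ with $g\xi\in\Lambda(z)$. Proposition~\ref{limits}(a) shows that a ray to $\xi$ stays within bounded distance of $Ko$. Its image under $g$ stays within bounded distance of $gKo\subseteq\Gamma_c\,go$, and hence of $\Gamma_co$. So $g\xi$ is a $\Gamma_c$-bounded point of $\Lambda(z)$, contrary to the choice of $c$.
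\end{proof}

\subsection{Arithmetic manifolds}

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $q$ and $k$ be the form and the field that define $M$. Since $M$ is closed, $q$ is anisotropic over $k$ by Godement's criterion, and $G_k$ commensurates $\pi_1(M)$; see~\cite{Mor} for both facts.

By Haglund and Wise~\cite{HW}, a finite index subgroup of $\pi_1(M)$ embeds in a right-angled Artin group. Such groups are residually torsion-free nilpotent~\cite{DK} and virtually RFRS~\cite{Agol08}, and both properties pass to subgroups. We may replace $M$ by a finite cover. So assume that $M$ is orientable, and that $\Gamma=\pi_1(M)$ is RFRS and embeds in a right-angled Artin group. Then $\Gamma$ satisfies the hypotheses of Theorem~\ref{vanish}.

For a group with a two-sided invariant order, $\cD_{\FF\Gamma}$ is the smallest division subring of $\FF((\Gamma))$ containing $\FF\Gamma$ (see \cite[Section~3]{OS}). By Lemma~\ref{division} it is contained in $D$. Extending scalars between division rings preserves dimensions, so
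\[b_j^{(2)}(M;\FF)=\dim_DH_j(\Gamma;D)=0\qquad\text{for }j>n/2.\]
Because $\Gamma$ embeds in a right-angled Artin group, we have by~\cite{AOS24}
\begin{equation}\label{inf}
b_i^{(2)}(M;\FF)=\inf_{M'}\frac{b_i(M';\FF)}{\deg(M'\to M)},
\end{equation}
where $M'$ runs over the finite covers of $M$. Poincar\'e duality in these covers gives $b_i^{(2)}(M;\FF)=b_{n-i}^{(2)}(M;\FF)$, so the vanishing also holds for $i<n/2$.

Part (a) and the first half of part (b) now follow from Theorem~\ref{KF}(b). If $n$ is even, then $b_{n/2}^{(2)}(M;\FF)=|\chi(M)|$, which is non-zero by the Chern--Gauss--Bonnet theorem. So by Theorem~\ref{KF}(a) no virtual epimorphism onto $\ZZ$ has a kernel of type $\FP_{n/2}(\FF)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{growth}]
We pass to a finite cover as in the previous proof.

(a) We use \cite[Theorem~B]{AOS24}, which concerns finite aspherical complexes whose groups embed in right-angled Artin groups. It says that if the infimum in \eqref{inf} vanishes in all degrees up to $r$, then for each $\varepsilon>0$ there is a finite cover all of whose finite covers have normalised Betti numbers less than $\varepsilon$ in those degrees. This proves the claim for $i<n/2$. Poincar\'e duality proves it for $i>n/2$. After decreasing $\varepsilon$, multiplicativity of the Euler characteristic proves it for $i=n/2$.

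(b) Let $M'$ be the finite cover given by Theorem~\ref{Main}(a), and let $M_d$ be its $d$-fold cyclic cover determined by the epimorphism onto $\ZZ$. The chain complex of $N\backslash\HH^n$ is a finite free complex over $\ZZ[t^{\pm1}]$. For every field $\FF$, the space $H_i(N;\FF)$ has finite dimension, so it is the torsion submodule of the cokernel of $\partial_{i+1}$ over $\FF[t^{\pm1}]$. Its dimension is therefore at most the difference between the highest and lowest exponents in a largest non-vanishing minor of $\partial_{i+1}$.

These minors are reductions of finitely many integral Laurent polynomials, so $b_i(N;\FF)$ is bounded independently of $\FF$. The Wang sequence gives $b_i(M_d;\FF)\leq b_i(N;\FF)+b_{i-1}(N;\FF)$ for every $d$. Finally, $H_i(M_d;\ZZ)$ can be generated by $\max_pb_i(M_d;\FF_p)$ elements.
\end{proof}

\end{document}
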